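\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\d}{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title[Regularity for the Boltzmann equation under temperature bounds]{Regularity for the Boltzmann equation conditional to mass, energy and temperature bounds}
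\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Boltzmann equation without cut-off and with hard potentials, we show that pointwise bounds on mass, energy and temperature imply $C^\infty$ and decay estimates, uniformly in time. Nothing is assumed on the entropy, the pressure tensor, or higher moments. The same holds for soft potentials with $\gamma+2s>0$ if the initial datum has finite moments. This proves a conjecture of Desvillettes and Villani in that range. The pointwise bounds are uniform as $s\to1$ and hold for the Landau equation. When $0<\gamma+2s\le2$, we also show that upper bounds on the mass and energy densities alone imply convergence to equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Boltzmann equation}
The phase space density $f(t,x,v)\ge0$ of a dilute gas in dimension $n\ge2$ evolves according to
\begin{equation}\label{eq:B}
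Yf:=\partial_tf+v\cdot\nabla_xf=Q(f,f)\quad\text{in }(0,t_*)\times\R^n\times\R^n,
\end{equation}
where $t_*\in(0,\infty]$ and
\[
Q(f,g)(v)=\int_{\R^n}\int_{\Sp}\big(f(v_*')g(v')-f(v_*)g(v)\big)|v-v_*|^\gamma b(\cos\theta)\d\sigma\d v_*.
\]
Here $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. We consider kernels without cut-off: for some $s\in(0,1)$ and $\Lambda\ge1$,
\begin{equation}\label{eq:b}
\Lambda^{-1}(1-s)\le b(\cos\theta)\,|\sin(\theta/2)|^{n-1+2s}\le\Lambda(1-s).
\end{equation}
The potential is called hard if $\gamma>0$ and soft otherwise. The mass density, mean velocity, temperature and energy density of the gas are
\[
\rho=\int f\d v,\qquad \bar v=\frac1\rho\int fv\d v,\qquad T=\frac1{n\rho}\int f|v-\bar v|^2\d v,\qquad E=\frac12\int f|v|^2\d v.
\]
We write $\jp v=(1+|v|^2)^{1/2}$ and work with the class of solutions of \cite{ImSi22,FRW24}.

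\begin{definition}
A \emph{solution} is a nonnegative $C^\infty$ function, periodic in $x$, that satisfies \eqref{eq:B} pointwise, is such that $\jp v^qf$ is bounded on compact time intervals for every $q$, and has $\int|D_v^2f|\jp v^{\gamma+2s}\d v<\infty$ at every $(t,x)$.
\end{definition}

\subsection{Regularity for the Boltzmann equation}
Desvillettes and Villani \cite{DeVi05} obtained convergence to equilibrium for solutions that are smooth and decaying uniformly in time. They conjectured that such estimates should follow from a priori control of $\rho$, $\bar v$ and $T$ (see the account in \cite[Section 1.2]{FRW24}), that is, from
\begin{equation}\label{eq:H}
0<m_0\le\rho(t,x)\le M_0,\qquad E(t,x)\le E_0,\qquad T(t,x)\ge T_0>0.
\end{equation}

Imbert and Silvestre \cite{ImSi22}, building on \cite{Sil16,IMS20a,ImSi20}, proved the estimates for $\gamma+2s\in[0,2]$ when the temperature bound is strengthened to an upper bound on the entropy density $\int f\log f\d v$. The work closest to ours is that of Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW24}. For hard potentials they replaced the entropy bound by two assumptions, both pointwise in $(t,x)$:
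\begin{itemize}
\item[(a)] two eigenvalues of the pressure tensor $\int f\,(v-\bar v)\otimes(v-\bar v)\d v$ are bounded below;
\item[(b)] $\int f|v|^q\d v$ is bounded for some $q>n$ with $q\ge\gamma+2s$.
\end{itemize}
Assumption (a) keeps $f(t,x,\cdot)$ from concentrating on a line, and (b) keeps the temperature from being carried by a few very fast particles. As they explain, ellipticity of the collision operator may be lost in either situation, so their method does not reach \eqref{eq:H}.

Henderson, Snelson and Tarfulea \cite{HST20} need only upper bounds on $\rho$ and $E$, for $n=3$. Their constants depend on the length of the time interval and on a pointwise lower bound for the initial datum. A continuation criterion of another kind is given in \cite{GHS26}.

\subsection{Main results}
We show that (a) and (b) can both be removed. For soft potentials we need the locally averaged moments of the initial datum, so we set
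\[
\cM_q(t)=\sup_{x_0}\int_{B_1(x_0)}\int_{\R^n}f(t,x,v)\jp v^q\d v\d x,\qquad \cM_q^{\rm in}=\liminf_{t\downarrow0}\cM_q(t).
\]

\begin{theorem}\label{thm:smooth}
Let $s\in(0,1)$ and $\gamma+2s>0$, and let $f$ be a solution satisfying \eqref{eq:H}. If $\gamma\le0$, assume that $\cM_q^{\rm in}<\infty$ for all $q$. Then, for all $\tau>0$, $k\ge0$ and $\nu\in\mathbb N^{1+2n}$,
\[
\|\jp v^kD^\nu f\|_{L^\infty([\tau,t_*)\times\R^n\times\R^n)}\le C.
\]
If $\gamma>0$, then $C$ depends only on $n,s,\gamma,\Lambda,m_0,M_0,E_0,T_0,\tau,k,\nu$. If $\gamma\le0$, it also depends on the numbers $\cM_q^{\rm in}$.
\end{theorem}

The new part is the case $\nu=0$, from which the rest follows by \cite{ImSi22,FRW24}. We prove it in the following more precise form.

\begin{theorem}\label{thm:main}
Let $0<s_0\le s<1$ and $\gamma+2s_0>0$, and let $f$ be a solution satisfying \eqref{eq:H}. Then, for all $\tau>0$ and $k\ge0$,
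\[
\|\jp v^kf\|_{L^\infty([\tau,t_*)\times\R^n\times\R^n)}\le C.
\]
If $\gamma>0$, then $C$ depends only on $n,s_0,\gamma,\Lambda,m_0,M_0,E_0,T_0,\tau,k$. If $\gamma\le0$, it also depends on $\cM_q^{\rm in}$, assumed finite, for one $q=q(n,s_0,\gamma,\Lambda,k)$.
\end{theorem}

The constants are independent of $t_*$ and of the period. Cold Maxwellians show that they must depend on $T_0$. For $\gamma\le0$, \eqref{eq:H} alone does not even give an $L^\infty$ bound (Remark \ref{rem:sharp}), so some information on the tail is necessary. We do not reach the endpoint $\gamma+2s=0$, which \cite{ImSi22} covers under the entropy bound, nor the range $\gamma+2s<0$.

\subsection{Strategy of the proof}
One has $Q(f,g)=\cL_fg+c_fg$, where $\cL_f$ is an integro-differential operator of order $2s$ and $c_f$ is a multiple of $f*|\cdot|^\gamma$. The associated energy is
\[
\cE_f(g)=\int_{\R^n}\Gamma_f(g)\d v,\qquad \Gamma_f(g)=\cL_f(g^2)-2g\cL_fg\ge0.
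\]
We call a constant \emph{structural} if it depends only on $n,s_0,\gamma,\Lambda$. Throughout, $s\ge s_0$, $\gamma+2s_0>0$ and $R\ge2$. The symbol $R^C$ denotes a structural power of $R$, which absorbs structural factors.

\subsubsection{Subellipticity conditions}
Our basic assumptions on $f=f(v)\ge0$ are
\begin{gather}
\int_{\R^n}f\jp v^{\gamma+2s}\d v\le R,\tag{$U_R$}\label{U}\\
\int_{B_R\setminus B_{1/R}(w)}f\d v\ge\frac1R\quad\text{for all }w\in\R^n.\tag{$N_R$}\label{N}
\end{gather}
Both become weaker as $R$ grows. They allow $f$ to approach a sum of two Dirac masses, so they do not make $\cL_f$ uniformly elliptic. They do make it subelliptic.

\begin{proposition}\label{prop:sub}
There is a structural $\alpha\in(0,1]$ such that, under \eqref{U} and \eqref{N}, every $g\in C^2(\R^n)$ vanishing outside $B_R$ satisfies:
\begin{itemize}
\item[(i)] (Subellipticity) $\|g(\cdot+h)-g\|_2^2\le R^C|h|^\alpha\big(\cE_f(g)+\|g\|_2^2\big)$ for all $h\in\R^n$.
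\item[(ii)] (Hardy inequality) $\int c_fg^2\d v\le\eta\,\cE_f(g)+(R/\eta)^C\|g\|_2^2$ for all $\eta\in(0,1]$.
\end{itemize}
\end{proposition}

The reason is that collisions with particles of velocity $a$ diffuse along spheres centered at $a$, and rotations about two distinct centers generate all translations.

\subsubsection{From subellipticity to regularity}
Assumption \eqref{eq:H} does not imply \eqref{N} for a controlled $R$. We therefore take $R$ to be a power of the unknown speed beyond which $f$ decays. De Giorgi's method gives a local boundedness estimate whose constants are \emph{polynomial} in $R$. Meanwhile, the moments $\cM_q$ of every order can be bounded with no ellipticity at all. A moment of high enough order beats the polynomial loss, and this bounds $R$.

\subsubsection{Related results}
The spherical diffusion contained in $Q$ is well known, see for instance \cite{He18}, and our use of commutators is in the spirit of H\"ormander \cite{Hor67}. For spatially homogeneous equations, smoothing of data other than a single Dirac mass was shown in \cite{MoYa12,FoHe21}. De Giorgi's method was developed for kinetic equations in \cite{GIMV19,ImSi20,AMSY20,ImLo25}, among others. Our averaging lemma is a variant of those in \cite{GLPS88,DLM91}. The moment estimate goes back to Povzner \cite{Pov62}, and moments are also used under hydrodynamic bounds in \cite{CaSn20}. Absorbing a weighted supremum with the help of moments is also the idea of \cite{FRW24}, where the moments are pointwise in $x$ and the local estimate is a H\"older estimate.

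\subsection{Convergence to equilibrium}
For the behavior at large times, both lower bounds in \eqref{eq:H} can be dropped as well.

\begin{theorem}\label{thm:eq}
Let $s\in(0,1)$ and $0<\gamma+2s\le2$. Let $f>0$ be a solution with $t_*=\infty$ such that $\rho\le M_0$ and $E\le E_0$. Then $\rho$ and $T$ have positive lower bounds on $[1,\infty)\times\R^n$. Consequently, every $\jp v^kD^\nu f$ is bounded for $t\ge2$, and $f$ converges to a Maxwellian faster than any power of $1/t$, as in \cite[Theorem 2]{DeVi05}.
\end{theorem}

These lower bounds come from a compactness argument and are not explicit. The qualitative assumption $f>0$ serves only to justify the $H$-theorem. For $n=3$ and $\gamma<1$ it holds for every nonzero solution, by \cite{HST20}.

\subsection{The grazing collision limit and the Landau equation}
Theorem \ref{thm:main} is uniform as $s\to1$. Pointwise bounds with this property were asked for in \cite[Section 1.2.2]{ImSi22}. The uniform decay estimates of \cite[Theorem 1.6]{FRW24} assume (a), and (b) for all $q$. Our proof also applies to the limiting Landau operator
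\begin{equation}\label{eq:Landau}
Q(f,g)=\nabla_v\cdot\big(A_f\nabla_vg-(\nabla_v\cdot A_f)g\big),\qquad A_f=f*\Big[|z|^{\gamma+2}\Big(I-\frac{z\otimes z}{|z|^2}\Big)\Big].
\end{equation}

\begin{theorem}\label{thm:Landau}
Theorem \ref{thm:main} holds for the Landau equation with any $\gamma>-2$. Theorem \ref{thm:smooth} holds for it with any $\gamma\ge0$.
\end{theorem}

\subsection{Outline}
Section \ref{sec:prelim} collects formulas for $Q$ and an averaging lemma. Section \ref{sec:aux} draws consequences from \eqref{eq:H}. We prove Proposition \ref{prop:sub} in Section \ref{sec:sub} and the local boundedness estimate in Section \ref{sec:DG}. Theorems \ref{thm:smooth} and \ref{thm:main} are proved in Section \ref{sec:main}, Theorem \ref{thm:eq} in Section \ref{sec:eq}, and Theorem \ref{thm:Landau} in Section \ref{sec:Landau}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The collision operator}
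We replace $b(\cos\theta)$ by $(b(\cos\theta)+b(-\cos\theta))\1_{\theta\le\pi/2}$, which leaves $Q(f,f)$ unchanged. Let $\beta(\theta)$ be this new kernel times $|\mathbb S^{n-2}|\sin^{n-2}\theta$. By \eqref{eq:b},
\begin{equation}\label{eq:beta}
\beta(\theta)\asymp(1-s)\theta^{-1-2s},\qquad \int\theta^2\beta\d\theta\asymp1,\qquad \int\min\{1,X^2\theta^2\}\beta\d\theta\le CX^{2s}\quad(X>0),
\end{equation}
with structural constants. All integrals in $\theta$ are over $(0,\pi/2)$. Put $z=v-v_*$ and $\sigma=\cos\theta\,z/|z|+\sin\theta\,\omega$, with $\omega\perp z$ a unit vector. Then
\begin{equation}\label{eq:jump}
v'-v=v_*-v_*'=-\sin^2(\theta/2)\,z+\tfrac12|z|\sin\theta\,\omega,
\end{equation}
and the usual weak form reads
\begin{equation}\label{eq:weak}
\int Q(f,g)\psi\d v=\iint f(v_*)g(v)|z|^\gamma\int\beta(\theta)\fint_{\omega\perp z}\big(\psi(v')-\psi(v)\big)\d\omega\d\theta\d v_*\d v.
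\end{equation}
In polar coordinates about $a=v_*$, the collision sends $a+r\xi$ to $a+r\cos(\theta/2)\xi'$, where $\xi'$ is uniformly distributed among the unit vectors at angle $\theta/2$ from $\xi$. Exchanging $\xi$ with $\xi'$ and rescaling $r$ gives the decomposition $Q(f,g)=\cL_fg+c_fg$ (cf.\ \cite{Sil16}), where
\begin{equation}\label{eq:L}
\cL_fg(v)=\int f(a)|v-a|^\gamma\int\frac{\beta(\theta)}{\cos^{n+\gamma}\frac\theta2}\fint_{\omega\perp v-a}\big[g\big(v+|v-a|\tan\tfrac\theta2\,\omega\big)-g(v)\big]\d\omega\d\theta\d a,
\end{equation}
$c_f=c_\beta f*|\cdot|^\gamma$, and $c_\beta=\int(\cos^{-n-\gamma}\frac\theta2-1)\beta\d\theta\asymp1$. The same rescaling gives $\cE_f(g)=\int f(a)\cE_a(g)\d a$, with
\begin{equation}\label{eq:Ea}
\cE_a(g)=\int_0^\infty r^{n-1+\gamma}\int\beta(\theta)\int_{\Sp}\fint_{\angle(\xi,\xi')=\theta/2}\big[g(a+r\xi')-g(a+r\cos\tfrac\theta2\,\xi)\big]^2\d\xi'\d\xi\d\theta\d r.
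\end{equation}
Terms odd in $\omega$ average to zero. Hence Taylor's formula and \eqref{eq:beta} yield
\begin{equation}\label{eq:upper}
|\cL_f\psi|\le C\|\psi\|_{C^2}\,f*|\cdot|^{\gamma+2s},\qquad
\Big|\int Q(f,g)\psi\Big|\le C\|\psi\|_{C^2}\int|g|\big(c_f+f*|\cdot|^{\gamma+2s}\big).
\end{equation}
Under \eqref{U} we have $\int f\le R$, and $f*|\cdot|^{\gamma+2s}\le R^C$ in $B_R$.

For $\Phi\in C^2(\R)$ let $D_\Phi(W)=\cL_f\Phi(W)-\Phi'(W)\cL_fW$. This is linear in $\Phi$, and by \eqref{eq:L} it is nonnegative when $\Phi$ is convex. Therefore
\begin{equation}\label{eq:D}
|\Theta''|\le C\Phi''\quad\Longrightarrow\quad|D_\Theta(W)|\le CD_\Phi(W).
\end{equation}

We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_1$. We write $u_\eps$ for the standard mollification of $u$ in the variable $v$ at scale $\eps$.

\subsection{Velocity averages}
For a compactly supported distribution $F$ on $\R^{1+2n}$, let $\|F\|_*$ be the supremum of $|\langle F,\psi\rangle|$ over smooth $\psi$ with $\sup_{t,x}\|\psi(t,x,\cdot)\|_{C^2}\le1$. Let $P_j$ and $P_{\le J}$ be the Littlewood--Paley projections in $(t,x)$.

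\begin{lemma}\label{lem:av}
Let $0\le u\le1$ have compact support, vanish for $|v|\ge R$, and satisfy $\|u\|_1+\|Yu\|_*\le A$. Let $\bar u=\int u\varphi\d v$, where $\varphi=\varphi(v)$ is smooth and $\|\varphi\|_{C^2}\le1$. Then, for $\lambda\in(0,1]$ and $J\ge0$,
\[
|\{|\bar u-P_{\le J}\bar u|>\lambda\}|\le CR^n\lambda^{-2}2^{-J/4}A,\qquad|\{|\bar u|>\lambda\}|\le CR^n\lambda^{-2}A^{1+\delta_0},
\]
where $\delta_0=1/(8n+8)$ and $C=C(n)$.
\end{lemma}

\begin{proof}
Write $y=(t,x)$ and $V=(1,v)$. For $j\ge1$ and $\tau=2^{-3j/4}$ we have, as distributions,
\[
P_ju(y,v)=\fint_0^\tau P_ju(y-rV,v)\d r+\int_0^\tau\Big(1-\frac r\tau\Big)(P_jYu)(y-rV,v)\d r.
\]
Integrating against $\varphi$ gives $P_j\bar u=a_j+b_j$.

The first term is given by a Fourier multiplier bounded by $\min\{1,2/|\tau\xi\cdot V|\}$. The integral of its square over $v\in B_R$ is at most $CR^n/(\tau|\xi|)$. Indeed, if $|\xi_x|\ge|\xi|/(4R)$ one integrates in the direction of $\xi_x$, and otherwise $|\xi\cdot V|\ge|\xi|/2$. Since $\|u\|_2^2\le A$, Cauchy--Schwarz and Plancherel give $\|a_j\|_2^2\le CR^n2^{-j/4}A$.

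If $|\eta(y)|\le1$ and $r\le\tau$, the function $\varphi(v)(P_j\eta)(y+rV)$ has $C^2_v$ norm at most $C(\tau2^j)^2$. By duality, $\|b_j\|_1\le C\tau(\tau2^j)^2A=C2^{-j/4}A$. Summing over $j>J$ and using Chebyshev's inequality gives the first estimate.

For $A\ge1$ the second estimate follows from $|\{|\bar u|>\lambda\}|\le A/\lambda$. For $A<1$ choose $J$ with $2^J\asymp A^{-1/(2n+2)}$, so that $\|P_{\le J}\bar u\|_\infty\le C2^{(n+1)J}A\le C'A^{1/2}$. If $\lambda>2C'A^{1/2}$, we apply the first estimate with $\lambda/2$. Otherwise $A/\lambda\le2C'A^{3/2}\lambda^{-2}$.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

In this section constants may also depend on $m_0,M_0,E_0,T_0$. We first locate the mass of a function with a given decay. Set $k_0=2n+5+|\gamma|$.

\begin{lemma}\label{lem:mass}
There is $K_*$ with the following property. If $f(v)\ge0$ satisfies \eqref{eq:H} and $f\le(K/\jp v)^k$ for some $K\ge K_*$ and $k\ge k_0$, then \eqref{U} and \eqref{N} hold for all $R\ge K^{k_0}$.
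\end{lemma}

\begin{proof}
For $|v|\ge K$ we have $f\le(K/|v|)^{k_0}$. Hence
\[
\int f\jp v^{\gamma+2}\le CK^{n+\gamma+2},\qquad\int_{|v|\ge K^2}f|v|^2\le CK^{2n+4-k_0}\le\frac CK.
\]
The first bound gives \eqref{U}. If $|w|\ge2K^2$, then $B_{K^2}$ is disjoint from $B_{1/R}(w)$ and carries mass at least $m_0/2$. If $|w|<2K^2$, then
\[
nm_0T_0\le\int f|v-w|^2\le\frac{M_0}{R^2}+9K^4\int_{B_{K^2}\setminus B_{1/R}(w)}f+\frac CK.
\]
For large $K$ the last integral is thus at least $cK^{-4}\ge1/R$.
\end{proof}

Next comes a Povzner inequality that is uniform over a family of weights. Set $m=2(n+2)$.

\begin{lemma}\label{lem:Pov}
Let $k\ge m$, $\ell\ge1$, $\Psi(y)=y^{k+m}/(y^m+\ell)$ and $\psi(v)=\Psi(\jp v^2)$. If $f$ is rapidly decaying and satisfies \eqref{eq:H}, then
\[
\int Q(f,f)\psi\d v\le-c\int f\psi\jp v^\gamma\d v+\frac C\ell,
\]
where $c,C>0$ may depend on $k$ but not on $\ell$.
\end{lemma}

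\begin{proof}
The function $p=y\Psi'/\Psi$ satisfies $k\le p\le k+m$ and $-m^2/4\le yp'\le0$. Hence $\Psi/y^2$ is increasing, and $y^2\Psi''/\Psi=p^2-p+yp'\in[0,C]$.

Let $y=\jp v^2\ge y_*=\jp{v_*}^2$. By \eqref{eq:jump},
\[
\jp{v'}^2-y=y_*-\jp{v_*'}^2=-(y-y_*)\sin^2(\theta/2)+|z|\sin\theta\;v_*\cdot\omega.
\]
We expand $\Psi$ to second order in the last term, which is odd in $\omega$. Since $\Psi''\le C\Psi(y)/y^2$ on $[1,2y]$,
\[
I:=\fint\big(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big)\d\omega\le F(\sin^2\tfrac\theta2)-F(0)+C\theta^2\Psi(y)\frac{|z|^2y_*}{y^2},
\]
where $F(r)=\Psi(y-r(y-y_*))+\Psi(y_*+r(y-y_*))$. By convexity, $F(r)-F(0)\le2r(F(\frac12)-F(0))\le0$ for $r\in[0,\frac12]$. If $y\ge4y_*$, then moreover $F(\frac12)\le2(\frac58)^2\Psi(y)\le F(0)-\frac7{32}\Psi(y)$. Thus
\begin{equation}\label{eq:Pov}
I\le\theta^2\psi(v)\big(-c\1_{\jp v\ge2\jp{v_*}}+C|z|^2\jp{v_*}^2\jp v^{-4}\big).
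\end{equation}
We have $|z|\asymp\jp v$ when $\jp v\ge2\jp{v_*}$, and $|z|^{\gamma+2}\le C\jp v^{\gamma+2}$ because $\gamma>-2$. Symmetrizing \eqref{eq:weak} in $v,v_*$, we obtain
\[
\int Q(f,f)\psi\le\int f\psi\jp v^\gamma\Big(-c\int_{\jp{v_*}\le\jp v/2}f(v_*)\d v_*+C\jp v^{-2}\Big)\d v.
\]
By the mass and energy bounds, the bracket is at most $-cm_0/4$ outside a fixed ball. Inside that ball, $\psi\le C/\ell$.
\end{proof}

Letting $\ell$ depend on $(t,x)$, we get moment bounds that are uniform in time and in the period.

\begin{proposition}\label{prop:mom}
Let $f$ be a solution satisfying \eqref{eq:H}, and let $q\ge2m$ and $t_0\ge\tau>0$. Then $\cM_q(t_0)\le C_{q,\tau}$ if $\gamma>0$, and $\cM_q(t_0)\le C_q(1+\cM_{2q}^{\rm in})$ if $\gamma\le0$.
\end{proposition}

\begin{proof}
Fix $x_0$. For $t\le t_0$, take $\psi$ as in Lemma \ref{lem:Pov} with $k=q/2$ and
\[
\ell(t,x)=\big(1+\eta(t_0-t)+\eta\jp{x-x_0}\big)^{n+2},\qquad\eta\in(0,1).
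\]
Since $|Y\ell|\le C\eta\jp v\ell^{1-1/(n+2)}$,
\[
|Y\psi|=\frac{\psi\,|Y\ell|}{\jp v^{2m}+\ell}\le C\eta\psi\jp v^{1-\frac{2m}{n+2}}=C\eta\psi\jp v^{-3}\le C\eta\psi\jp v^\gamma.
\]
We fix $\eta$ small and integrate over $(x,v)\in\R^{2n}$ to get
\begin{equation}\label{eq:ode}
\frac{\mathrm d}{\mathrm dt}\iint f\psi\le-\frac c2\iint f\psi\jp v^\gamma+C\int\frac{\d x}\ell.
\end{equation}
Note that $1/\ell$ is integrable on $(-\infty,t_0)\times\R^n$, that $\psi\le\jp v^{2q}/\ell$, and that $\psi(t_0,x,v)\ge c\jp v^q$ for $x\in B_1(x_0)$. Integrating \eqref{eq:ode} gives $\cM_q(t_0)\le C(1+\cM_{2q}(t_1))$ for all $t_1\in(0,t_0)$. This settles the case $\gamma\le0$.

For $\gamma>0$, let $d(t)=\min\{1,t-\tau/2\}$ and $N=1+2q/\gamma$. Distinguishing whether or not $\jp v^\gamma\ge2N/(cd)$, we find
\[
Nd^{N-1}\psi\le\frac c2d^N\psi\jp v^\gamma+\frac C\ell.
\]
Since $\rho\le M_0$, it follows that $\frac{\mathrm d}{\mathrm dt}\big(d^N\iint f\psi\big)\le C\int\ell^{-1}\d x$. We integrate over $(\tau/2,t_0)$.
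\end{proof}

\section{Proof of subellipticity}\label{sec:sub}

A \emph{rotation about $a$ of angle $\phi$} is a map $v\mapsto a+O_\phi(v-a)$, where $O_\phi$ rotates a two-dimensional subspace by $\phi$ and fixes its orthogonal complement.

\subsection{Rotations about one center}

\begin{lemma}\label{lem:rot}
If $O$ is a rotation about $a$ of angle $\phi\in[-1,1]$, then
\[
\int|v-a|^\gamma|g(Ov)-g(v)|^2\d v\le C|\phi|^{2s_0}\cE_a(g).
\]
\end{lemma}

\begin{proof}
Fix $r$ and let $G(\xi)=g(a+r\xi)=\sum_lG_l(\xi)$ be the expansion in spherical harmonics. Let $M_tG(\xi)$ be the mean of $G$ over the unit vectors at angle $t$ from $\xi$. The inner average in \eqref{eq:Ea} is at least the variance $M_{\theta/2}(G^2)-(M_{\theta/2}G)^2$. By the Funk--Hecke formula, the integral of this variance over $\Sp$ is
\[
\sum_l\big(1-\lambda_l(\theta/2)^2\big)\|G_l\|_2^2,
\]
where $\lambda_l$ is the zonal harmonic of degree $l$ with $\lambda_l(0)=1$. It satisfies $|\lambda_l|\le1$ and
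\[
-\lambda_l'(t)=\frac{\mu_l}{\sin^{n-2}t}\int_0^t\lambda_l(t')\sin^{n-2}t'\d t',\qquad\mu_l=l(l+n-2).
\]
For $l\ge1$ and $t\le\mu_l^{-1/2}$ this gives first $\lambda_l(t)\ge1/2$, and then $1-\lambda_l(t)\ge c\mu_lt^2$. Hence
\[
\int\big(1-\lambda_l(\theta/2)^2\big)\beta\d\theta\ge c(1-s)\mu_l\int_0^{\mu_l^{-1/2}}\theta^{1-2s}\d\theta\ge cl^{2s}.
\]
On harmonics of degree $l$, the rotation acts unitarily with eigenvalues $e^{ij\phi}$, $|j|\le l$. Therefore
\[
\|G_l\circ O_\phi-G_l\|_2^2\le\min\{4,l^2\phi^2\}\|G_l\|_2^2\le4l^{2s}|\phi|^{2s_0}\|G_l\|_2^2.
\]
We sum over $l$ and integrate against $r^{n-1+\gamma}\d r$.
\end{proof}

\subsection{Rotations about two centers}

\begin{lemma}\label{lem:ten}
Let $a,b\in\R^n$, $d=|a-b|>0$, $\eta,\phi\in(0,1]$ and $|h|\le d\eta\phi/4$. The translation by $h$ is a composition $O_1\circ\dots\circ O_{10}$, where each $O_i$ is a rotation about $a$ with angle in $[-\eta,\eta]$ or a rotation about $b$ with angle in $[-\phi,\phi]$.
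\end{lemma}

\begin{proof}
We rotate only in a plane containing $h$ and $b-a$. We may thus work in $\mathbb C$, with $a=0$ and $b=d$. Let $O^a_t(z)=e^{it}z$ and $O^b_t(z)=d+e^{it}(z-d)$.

The map $O^a_{-t}O^b_t$ is the translation by $d(e^{-it}-1)$. Choose $t=-\arcsin(\operatorname{Im}h/d)$, so that $|t|\le\eta\phi$. It remains to translate by a real number of modulus at most $2|h|\le d\eta\phi/2$.

The commutator $O^a_tO^b_\phi O^a_{-t}O^b_{-\phi}$ is the translation by $-d(1-e^{it})(1-e^{i\phi})$. Composing it with the commutator for $(-t,-\phi)$ gives the translation by
\[
2d\sin t\sin\phi\,\big(1-\tan\tfrac t2\tan\tfrac\phi2\big).
\]
As $t$ ranges over $[-\eta,\eta]$, this covers $[-d\eta\phi/2,d\eta\phi/2]$.
\end{proof}

We use the lemma through the identity
\begin{equation}\label{eq:tel}
g(\cdot+h)-g=\sum_{i=1}^{10}(g\circ O_i-g)\circ O_{i+1}\circ\dots\circ O_{10}.
\end{equation}

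\begin{proof}[Proof of Proposition \ref{prop:sub}]
Let $a,b\in B_{2R}$ with $d=|a-b|\ge1/R$, and put $\cN=\cE_a(g)+\cE_b(g)+\|g\|_2^2$.

\textbf{Step 1.} We claim that every rotation $O$ about $a$ or $b$ of angle $\phi\in[-1,1]$ satisfies
\begin{equation}\label{eq:unw}
\|g\circ O-g\|_2^2\le R^C|\phi|^{2\alpha}\cN,
\end{equation}
where $\alpha>0$ is structural and $\alpha=s_0$ if $\gamma\le0$. By symmetry we may take the center to be $a$. For $\gamma\le0$ the claim follows from Lemma \ref{lem:rot}, since $g\circ O-g$ vanishes outside $B_{3R}(a)$.

For $\gamma>0$, let $J\ge1$ be an integer and $r=d/(4J^2)$. Rotate $B_r(a)$ about $b$, in a plane containing $a-b$, by the angles $j/J^2$, $1\le j\le J$. The resulting balls are disjoint, so on one of them the integral of $g^2$ is at most $\|g\|_2^2/J$. Since $|v-b|\ge d/2$ in $B_r(a)$, Lemma \ref{lem:rot} gives
\[
\int_{B_r(a)}g^2\le\frac2J\|g\|_2^2+R^CJ^{-2s_0}\cE_b(g)\le R^CJ^{-s_0}\cN.
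\]
Using Lemma \ref{lem:rot} for $O$ outside $B_r(a)$, we get $\|g\circ O-g\|_2^2\le R^C(J^{2\gamma}|\phi|^{2s_0}+J^{-s_0})\cN$. The choice $J=\lceil|\phi|^{-s_0/(2\gamma)}\rceil$ proves \eqref{eq:unw}.

\textbf{Step 2.} For $|h|\le d/4$ we apply Lemma \ref{lem:ten} with $\eta=\phi=(4|h|/d)^{1/2}$. By \eqref{eq:tel} and \eqref{eq:unw},
\[
\|g(\cdot+h)-g\|_2^2\le R^C|h|^\alpha\cN.
\]
For $|h|>d/4$ this is trivial. We integrate it against $f(a)f(b)$ over the pairs $a,b\in B_R$ with $|a-b|\ge1/R$. These have total weight at least $R^{-2}$ by \eqref{N}, and $\int f\le R$. This proves (i).

\textbf{Step 3.} If $\gamma\ge0$, then $c_f\le R^C$ in $B_R$ and (ii) is clear. Let $\gamma<0$. We now take advantage of the singular weight in Lemma \ref{lem:rot}. For $\phi\in(0,1]$ put
\[
\eta=\phi^{1+\gamma/(2s_0)},\qquad r=\frac{d\eta\phi}8,\qquad\kappa=\frac{4s_0^2}{4s_0+\gamma},
\]
so that $\phi^{2s_0}=(8r/d)^\kappa$. Since $\gamma+2s_0>0$, we have $\eta\le1$ and
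\[
\kappa<2s_0\le n,\qquad\kappa+\gamma=\frac{(2s_0+\gamma)^2}{4s_0+\gamma}>0.
\]
Let $|h|\le2r$ and apply Lemma \ref{lem:ten}. Each $O_i$ increases the distance to $a$ by at most $d\phi$. So for $v\in B_r(a)$, all the points appearing in \eqref{eq:tel} lie in $B_{11d\phi}(a)$. Using Lemma \ref{lem:rot} for the rotations about $a$, and \eqref{eq:unw} for those about $b$, we obtain
\[
\int_{B_r(a)}|g(v+h)-g(v)|^2\d v\le R^C\big(\phi^{-\gamma}\eta^{2s_0}+\phi^{2s_0}\big)\cN\le R^Cr^\kappa\cN.
\]
If $g_r$ is the mean of $g$ on $B_r(a)$, it follows that $\int_{B_r(a)}|g-g_r|^2\le R^Cr^\kappa\cN$ for all $r\le d/8$. For larger $r$ this is trivial. Hence $|g_r-g_{2r}|^2\le R^Cr^{\kappa-n}\cN$. As $\kappa<n$ and $g_r\to0$ when $r\to\infty$, summation gives $g_r^2\le R^Cr^{\kappa-n}\cN$. Thus $\int_{B_r(a)}g^2\le R^Cr^\kappa\cN$ for all $r>0$. Summing over dyadic annuli,
\[
\int|v-a|^\gamma g^2\d v\le r^\gamma\|g\|_2^2+R^Cr^{\kappa+\gamma}\cN.
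\]
We average over $b\in B_R\setminus B_{1/R}(a)$ with weight $f(b)$, and then integrate against $f(a)$ over $B_{2R}$. For $a\notin B_{2R}$ we use $|v-a|^\gamma\le1$. The result is
\[
\int c_fg^2\le R^Cr^{\kappa+\gamma}\cE_f(g)+R^Cr^\gamma\|g\|_2^2\qquad(0<r\le1),
\]
and (ii) follows by choosing $r$.
\end{proof}

\section{Proof of local boundedness}\label{sec:DG}

Let $f$ be a solution and $Z_r=(t_0-r,t_0]\times B_r(x_0)$, with $1/R<t_0<t_*$. We assume that $f(t,x,\cdot)$ satisfies \eqref{U} for all $(t,x)\in Z_{1/R}$. We consider bounded smooth functions $W$ such that
\begin{equation}\label{eq:W}
YW=\cL_fW+S\quad\text{in }Z_{1/R}\times\R^n,\qquad W\le0\quad\text{for }|v|\ge R.
\end{equation}

\subsection{A linear estimate}
Fix a smooth $\Theta:\R\to[0,1]$ with $\Theta=0$ on $(-\infty,\frac12]$ and $\Theta=1$ on $[1,\infty)$.

\begin{lemma}\label{lem:en}
Let $r\le1/R$, and let $\zeta(t,x)\in[0,1]$ be smooth on $\{t\le t_0\}$ and supported in $Z_r$. Then $u=\1_{t\le t_0}\,\zeta\,\Theta(W)$ satisfies
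\[
\|u\|_1+\|Yu\|_*+\int_{Z_r}\cE_f(u)\le R^C(1+\|\nabla\zeta\|_\infty)\int_{Z_r\times\R^n}(W+S_+)\1_{W>0}.
\]
\end{lemma}

\begin{proof}
Fix a smooth convex $\Phi$ with $\Phi=0$ on $(-\infty,0]$, $\Phi''>0$ on $(0,2)$ and $\Phi'\le1$. We omit the argument $W$. By \eqref{eq:W},
\begin{equation}\label{eq:chain}
Y\Phi=Q(f,\Phi)-c_f\Phi-D_\Phi+\Phi'S.
\end{equation}
We multiply by $\zeta$ and integrate. Since $\int Q(f,\Phi)\d v=0$,
\begin{equation}\label{eq:en}
\int_{t=t_0}\zeta\Phi+\int\zeta\big(c_f\Phi+D_\Phi+\Phi'|S|\big)\le\int|Y\zeta|\Phi+2\int\zeta\Phi'S_+.
\end{equation}
The right-hand side obeys the asserted bound, and so does $\int\zeta\Phi$. Identity \eqref{eq:chain} also holds for $\Theta$, so
\[
Yu=-\delta_{t=t_0}\zeta\Theta+\1_{t\le t_0}\big[\Theta\,Y\zeta+\zeta\big(Q(f,\Theta)-c_f\Theta-D_\Theta+\Theta'S\big)\big].
\]
We have $\Theta\le C\Phi$, $|\Theta'|\le C\Phi'$ and $|\Theta''|+|(\Theta^2)''|\le C\Phi''$. Hence \eqref{eq:upper}, \eqref{eq:D} and \eqref{eq:en} bound $\|u\|_1+\|Yu\|_*$. Finally, $\Gamma_f(\Theta)=D_{\Theta^2}-2\Theta D_\Theta\le CD_\Phi$, which bounds the energy.
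\end{proof}

The second alternative in the next statement will only be used for Theorem \ref{thm:eq}.

\begin{proposition}\label{prop:DG}
There are structural constants $p\ge4$ and $C_0$ such that the following holds. Let $W$ satisfy \eqref{eq:W}. Assume that at each $(t,x)\in Z_{1/R}$, either $f$ satisfies \eqref{N} or $|\{v:W\ge2\}|\ge1/R$. If, in $Z_{1/R}\times\R^n$,
\[
\|(W+S_+)\1_{W>0}\|_p\le R\qquad\text{and}\qquad|\{W>0\}|\le R^{-C_0},
\]
then $W(t_0,x_0,\cdot)\le1$.
\end{proposition}

\begin{proof}
Let $r_j=(1+2^{-j})/(2R)$, $l_j=1-2^{-j}$ and $\Omega_j=\{W>l_j\}\cap(Z_{r_j}\times\R^n)$. We apply Lemma \ref{lem:en} in $Z_{r_j}$ to $2^{j+1}(W-l_j)$, with $\zeta=1$ on $Z_{r_{j+1}}$ and $|\nabla\zeta|\le C2^jR$. The resulting $u$ equals $1$ on $\Omega_{j+1}$. By H\"older's inequality,
\[
\|u\|_1+\|Yu\|_*+\int\cE_f(u)\le A:=R^C4^j|\Omega_j|^{1-1/p}.
\]
For $\eps\in(0,1]$ we cover $\Omega_{j+1}\subset\{|v|<R\}$ by three sets.
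\begin{itemize}
\item The points where \eqref{N} holds and $u_\eps\le1/2$. By Proposition \ref{prop:sub}(i) and Chebyshev's inequality, they have measure at most $R^C\eps^\alpha A$.
\item The points where $u_\eps>1/2$. For each fixed $v\in B_R$ we apply Lemma \ref{lem:av}, with $\varphi$ a normalized translate of the mollifier and $\lambda=c\eps^{n+2}$. Their measure is at most $R^C\eps^{-2n-4}A^{1+\delta_0}$.
\item The points where \eqref{N} fails. There $\int u\d v\ge1/R$. By Lemma \ref{lem:av} with $\varphi=1$, their measure is at most $R^CA^{1+\delta_0}$.
\end{itemize}
If $A\le1$, we take $\eps=A^{\delta_0/(2n+4+\alpha)}$ and get $|\Omega_{j+1}|\le R^CA^{1+\delta}$ with $\delta=\alpha\delta_0/(2n+4+\alpha)$. If $A>1$, the same bound follows from $|\Omega_{j+1}|\le A$. With $p=2(1+\delta)/\delta$ this reads
\[
|\Omega_{j+1}|\le R^C16^j|\Omega_j|^{1+\delta/2}.
\]
Hence $|\Omega_j|\to0$ if $C_0$ is large. So $W\le1$ in $Z_{1/(2R)}\times\R^n$.
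\end{proof}

\subsection{A polynomial bound for the solution}

\begin{proposition}\label{prop:poly}
Assume that, for all $(t,x)\in Z_{1/R}$, $f$ satisfies \eqref{U} and \eqref{N}, and $f\le1$ for $|v|\ge R$. Then $f(t_0,x_0,\cdot)\le R^{C_1}$, with $C_1$ structural.
\end{proposition}

\begin{proof}
Let $g=(f-1)_+^p$, with $p$ from Proposition \ref{prop:DG}.

\textbf{Step 1.} At each $(t,x)\in Z_{1/R}$ we have
\begin{equation}\label{eq:Nash}
\|g\|_2^2\le\eta\,\cE_f(g)+(R/\eta)^{C_2}\qquad(0<\eta\le1),
\end{equation}
with $C_2$ a structural integer. Indeed, given $r>0$, let $\lambda=(2R/|B_r|)^p$. Then $|\{g>\lambda\}|\le R\lambda^{-1/p}=|B_r|/2$, so
\[
(g(v)-\lambda)_+^2\le2\fint_{B_r}|g(v+h)-g(v)|^2\d h.
\]
Proposition \ref{prop:sub}(i) now gives $\|g\|_2^2\le2\lambda^2|B_R|+R^Cr^\alpha(\cE_f(g)+\|g\|_2^2)$. We choose $r$ with $R^Cr^\alpha=\eta/2$.

\textbf{Step 2.} Since $g$ is a convex function of $f$, we have $Yg\le\cL_fg+pc_ff(f-1)_+^{p-1}$. Hence
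\[
Y(g^2)+\Gamma_f(g)\le Q(f,g^2)+2pc_f(2g^2+\1_{B_R}).
\]
Let $\zeta$ be a cut-off as in Lemma \ref{lem:en} with $\zeta=1$ on $Z_{1/(2R)}$ and $|\nabla\zeta|\le CR$. We integrate against $\zeta^{C_2+1}$, using $\int_{B_R}c_f\le R^C$ and Proposition \ref{prop:sub}(ii) with $\eta=1/(8p)$. This gives
\[
\int_{Z_{1/R}}\zeta^{C_2+1}\cE_f(g)\le R^{C_3}\int_{Z_{1/R}}\zeta^{C_2}\|g\|_2^2+R^{C_3}.
\]
By \eqref{eq:Nash} with $\eta=\zeta/(2R^{C_3})$, the right-hand side is at most half of the left-hand side plus $R^C$. So the left-hand side is at most $R^C$, and \eqref{eq:Nash} with $\eta=1$ yields
\[
\|(f-1)_+\|_{L^{2p}(Z_{1/(2R)}\times\R^n)}\le R^C.
\]
In $B_R$ we have $c_f\le R^C+C(f-1)_+*(|\cdot|^\gamma\1_{B_1})$. By Young's and H\"older's inequalities,
\[
\|f+c_ff\|_{L^p(Z_{1/(2R)}\times B_R)}\le R',
\]
where $R'\ge2R$ is a structural power of $R$.

\textbf{Step 3.} For $M\ge1$, the function $W=f/M-1$ satisfies \eqref{eq:W} with $S=c_ff/M$, and $|\{W>0\}|\le CR/M$. If $M$ is a large structural power of $R$, Proposition \ref{prop:DG} applies with $R'$ in place of $R$. It gives $f(t_0,x_0,\cdot)\le2M$.
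\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Pointwise bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $k\ge\max\{k_0,2k_0C_1\}$. Fix $t_1\in(\tau,t_*)$, put $d(t)=\min\{1,t-\tau/2\}$, and let
\[
X=\max_{[\tau/2,t_1]\times\R^n\times\R^n}d(t)\jp vf(t,x,v)^{1/k}.
\]
By periodicity and rapid decay, the maximum is attained at some $z_0=(t_0,x_0,v_0)$ with $t_0>\tau/2$. We must bound $X$ independently of $t_1$, and we may assume $X\ge1$. Set $K=2X/d(t_0)$ and $L=\jp{v_0}$. Since $1/K\le d(t_0)/2$ and $d$ is $1$-Lipschitz,
\begin{equation}\label{eq:touch}
f\le\Big(\frac K{\jp v}\Big)^k\quad\text{for }t\in\Big[t_0-\frac1K,t_0\Big],\qquad f(z_0)=\Big(\frac K{2L}\Big)^k.
\end{equation}
It suffices to bound $K$, so we assume $K\ge K_*$.

\textbf{Step 1.} By Lemma \ref{lem:mass}, \eqref{U} and \eqref{N} hold on this time interval for all $R\ge K^{k_0}$. Also $f\le1$ for $|v|\ge K$. Proposition \ref{prop:poly} gives
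\[
f\le M:=K^{k_0C_1}\quad\text{for }t\in\Big[t_0-\frac1{2K},t_0\Big].
\]
Evaluating at $z_0$ and using $k\ge2k_0C_1$, we find $K\le4L^2$. It remains to bound $L$, and we may assume $L\ge2$.

\textbf{Step 2.} Let
\[
\eps=\frac{f(z_0)}3\ge\frac{L^{-k}}3,\qquad G(v)=M\chi\Big(\frac{4v}L\Big),\qquad W=\frac{f-G}\eps-1.
\]
Since $|v_0|\ge L/2$, we have $W(z_0)=2$. For $t\in[t_0-\frac1{2K},t_0]$, Step 1 and \eqref{eq:touch} show that
\begin{equation}\label{eq:supp}
\{W>0\}\subset\{L/4\le|v|<6L\}\cap\{f>\eps\}.
\end{equation}
Moreover $YW=\cL_fW+S$ with $S=(c_ff+\cL_fG)/\eps$. By $f\le M$, Lemma \ref{lem:mass}, \eqref{eq:upper} and $K\le4L^2$, both $|W|$ and $|S|$ are bounded for $|v|<6L$ by a power of $L$. Hence there is $N$, depending only on $k$ and structural constants, such that $R=L^N\ge\max\{K^{k_0},6L\}$ fulfills every hypothesis of Proposition \ref{prop:DG}, except possibly the smallness of $|\{W>0\}|$.

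Since $W(z_0)=2$, that hypothesis must fail. By \eqref{eq:supp}, for every $q>0$,
\[
L^{-NC_0}<|\{W>0\}\cap(Z_{1/R}\times\R^n)|\le3L^k\Big(\frac4L\Big)^q\sup_{t\ge\tau/2}\cM_q(t).
\]
We take $q=\max\{2m,k+NC_0+1\}$. Then Proposition \ref{prop:mom} bounds $L$.
\end{proof}

\subsection{Smoothness of solutions}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Theorem \ref{thm:main}, $f\le C_k\jp v^{-k}$ for all $k$ and all $t\ge\tau/2$. In particular the entropy density is bounded there.

If $\gamma+2s\le2$, we apply \cite[Theorem 1.2]{ImSi22} from time $\tau/2$. It gives the desired estimates in terms of the bounds on mass, energy and entropy and, for $\gamma\le0$, of the norms $\|\jp v^kf(\tau/2)\|_\infty$.

If $\gamma+2s>2$, then $\gamma>0$, and \cite[Theorem 1.2]{FRW24} gives the estimates in terms of the mass bounds and the constants in (a) and (b). Condition (b) is now clear. For (a), any slab $\{|(v-\bar v)\cdot e|<\delta\}$ with $|e|=1$ has mass at most $C\delta\le m_0/2$ when $\delta$ is small. Hence $\int f|(v-\bar v)\cdot e|^2\ge\delta^2m_0/2$.
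\end{proof}

\begin{remark}\label{rem:sharp}
For $-2s<\gamma\le0$ and $s<1$, no $L^\infty$ bound follows from \eqref{eq:H} alone. Let $n=3$, and let $\mu_T$ be the centered Maxwellian of unit mass and temperature $T$. For $L\ge2$, let $f_L$ be the spatially homogeneous solution (see \cite{He12}) with datum
\[
(1-L^{-2})\mu_{L^{-2}}+L^{-2}\mu_{L^2}.
\]
It has $\rho=1$, $\bar v=0$ and $1\le T\le2$ at all times. Fix $r\in(\max\{1,2s\},2)$ and a smooth $\psi$ with $\psi=|v|^2$ in $B_1$, $\psi\ge1$ outside $B_1$, and $\psi=|v|^r$ outside $B_2$.

Consider the average $I$ from the proof of Lemma \ref{lem:Pov} for this $\psi$. It vanishes when $|v|^2+|v_*|^2\le1$, by conservation of energy. Elsewhere $|I|\le C(\theta|z|)^r$ because $\nabla\psi$ is $(r-1)$-H\"older continuous, and $|z|^{\gamma+r}\le C(\psi(v)+\psi(v_*))$. Hence $\frac{\mathrm d}{\mathrm dt}\int f_L\psi\le C\int f_L\psi$, and so $\int f_L(t)\psi\le Ce^{Ct}L^{r-2}$. Thus $f_L(t)\rightharpoonup\delta_0$ and $\|f_L(t)\|_\infty\to\infty$ as $L\to\infty$, for every $t>0$.
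\end{remark}

\section{Proof of convergence to equilibrium}\label{sec:eq}

The first two steps below follow the classical compactness approach to the large time behavior; see \cite{Des90,Lio94}, and \cite{AlVi02} for strong compactness without cut-off. The third step turns convergence in $L^1$ into a pointwise lower bound.

\begin{proof}[Proof of Theorem \ref{thm:eq}]
Let $\mathbb T$ be the torus defined by the periods. Since $f>0$, \eqref{eq:H} holds on each compact time interval by continuity. On such intervals all derivatives of $f$ decay rapidly by Theorem \ref{thm:smooth}, and $f$ has a Gaussian lower bound by \cite{IMS20b}. The $H$-theorem is therefore valid. With the mass and energy bounds, it gives $\sup_{t\ge1}\int_{\mathbb T\times\R^n}f|\log f|<\infty$ and
\begin{equation}\label{eq:diss}
\int_1^\infty\!\int_{\mathbb T}\iiint|z|^\gamma b(\cos\theta)\Big(\sqrt{f(v')f(v_*')}-\sqrt{f(v)f(v_*)}\Big)^2\d\sigma\d v_*\d v\d x\d t<\infty.
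\end{equation}
Take any $t_j\to\infty$ and $x_j\in\R^n$, and set $f_j(t)=f(t_j+t)$. Since $\gamma+2s\le2$, \eqref{U} holds everywhere for $R\ge M_0+2E_0$.

\textbf{Step 1.} We show that $(f_j)$ is relatively compact in $L^1_{\rm loc}(\R;L^1(\mathbb T\times\R^n))$. Fix $i\in\mathbb N$, $r\ge1$ and $\kappa>0$, and let
\begin{equation}\label{eq:Wj}
W_j=i\chi(v/r)-f_j/\kappa.
\end{equation}
For a fixed large $R_0$, this satisfies \eqref{eq:W} on any cylinder $Z_{1/R_0}$, with $S_j=-i\cL_{f_j}\chi(\cdot/r)-c_{f_j}f_j/\kappa$. By \eqref{eq:upper}, $W_j+(S_j)_+$ is bounded on $\{W_j>0\}$, uniformly in $j$. Let $u_j$ be the function from Lemma \ref{lem:en}. By that lemma and the first estimate of Lemma \ref{lem:av}, $(u_j)_\eps(\cdot,\cdot,v)$ is relatively compact in $L^1$ for each $\eps$ and $v$. Being uniformly Lipschitz in $v$, the sequence $(u_j)_\eps$ is relatively compact in $L^1(\R^{1+2n})$.

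Now let $R\ge R_0$. Where $f_j$ satisfies \eqref{N}, we estimate $u_j-(u_j)_\eps$ by Proposition \ref{prop:sub}(i). At any other $(t,x)$, the mass of $f_j$ in $B_R$ outside some ball of radius $1/R$ is less than $1/R$. There $u_j$ is within $C/R$, in $L^1_v$, of the Lipschitz function $\zeta\Theta(i\chi(v/r))$. Hence
\[
\|u_j-(u_j)_\eps\|_1\le C\big(R^C\eps^{\alpha/2}+R^{-1}+\eps\big),
\]
with constants independent of $j,R,\eps$. So $(u_j)$ is relatively compact in $L^1$.

It follows that $\Theta(i-f_j/\kappa)$ is relatively compact in $L^1_{\rm loc}$ for all $i$ and $\kappa$. The sum $\kappa\sum_{i=1}^N(1-\Theta(i-f_j/\kappa))$ differs from $\min\{f_j,N\kappa\}$ by at most $\kappa$. The entropy and energy bounds now give the claim. We pass to a subsequence converging in this space, and almost everywhere, to some $F$. It has the same total mass as $f$, and finite energy.

\textbf{Step 2.} We show that $F$ is a Maxwellian independent of $(t,x)$. By \eqref{eq:diss} and Fatou's lemma, $F(v')F(v_*')=F(v)F(v_*)$ almost everywhere. So $F(t,x,\cdot)$ is zero or a Maxwellian for almost every $(t,x)$; see \cite[Chapter 1]{Vil02}.

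For $\psi\in C_c^\infty$ we have $|\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)|^2\le C\min\{1,\theta^2|z|^2\}$. The symmetrized weak form, Cauchy--Schwarz, \eqref{eq:beta} and \eqref{eq:diss} then show that $Q(f_j,f_j)\to0$ as distributions. Thus $YF=0$, that is, $F(t,x,v)=F_0(x-tv,v)$.

Let $\mu(v)$ be the Maxwellian with the mass, momentum and energy of $\fint_{\mathbb T}F_0\d x$. As $t\to\infty$, the mass, momentum and energy densities of $F(t)$ converge in $L^1(\mathbb T)$ to those of $\mu$. This follows from the Riemann--Lebesgue lemma, after approximating $F_0$ in $L^1(\jp v^2\d v\d x)$ by trigonometric polynomials in $x$. Since $F$ is a local Maxwellian, $F(t)\to\mu$ almost everywhere along a sequence of times. By Scheff\'e's lemma the convergence holds in $L^1$. But $\|F(t)-\mu\|_1$ does not depend on $t$, so $F=\mu$.

\textbf{Step 3.} Choose $\kappa>0$ with $\mu\ge5\kappa$ in $B_2$, and take $i=4$, $r=1$ in \eqref{eq:Wj}. At each $(t,x)$, either $f_j\ge2\kappa$ on half of $B_1$, or $W_j\ge2$ on half of $B_1$. So the alternative in Proposition \ref{prop:DG} holds for a fixed large $R$. Consider the cylinder $Z_{1/R}$ based at $(0,x_j)$. There the set $\{W_j>0\}\subset\{|v|<2,\ f_j<4\kappa\}$ has measure tending to zero, and $W_j+(S_j)_+$ is bounded on it. For large $j$, Proposition \ref{prop:DG} gives $W_j(0,x_j,\cdot)\le1$, that is,
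\[
f(t_j,x_j,\cdot)\ge3\kappa\quad\text{in }B_1.
\]
The sequences $t_j$ and $x_j$ were arbitrary, so $\liminf_{t\to\infty}\inf_{\R^n\times B_1}f(t)>0$. Hence \eqref{eq:H} holds on $[1,\infty)$, and Theorem \ref{thm:smooth} applies from time $1$. In particular, the mass, energy and entropy bounds of \cite{ImSi22} hold for $t\ge2$. Under these bounds, convergence as in \cite[Theorem 2]{DeVi05} is proved in \cite[Section 1.1.1]{ImSi22}.
\end{proof}

\section{Regularity for the Landau equation}\label{sec:Landau}

\begin{proof}[Proof of Theorem \ref{thm:Landau}]
Take $s=s_0=1$. The operator \eqref{eq:Landau} equals $\cL_fg+c_fg$, with
\[
\cL_fg=A_f:D_v^2g,\qquad c_f=(n-1)(n+\gamma)f*|\cdot|^\gamma.
\]
By Taylor expansion, \eqref{eq:weak} and \eqref{eq:L} hold if $\int F(\theta)\beta\d\theta$ is read as $8(n-1)\lim_{\theta\to0}\theta^{-2}F(\theta)$. The proof of Theorem \ref{thm:main} used the form of $Q$ only through the following facts, all of which remain true.
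\begin{itemize}
\item The bounds \eqref{eq:upper} and the identity $\int Q(f,g)\d v=0$. These are immediate from \eqref{eq:Landau}.
\item The sign of $D_\Phi$, and \eqref{eq:D}. Here $D_\Phi(W)=\Phi''(W)A_f\nabla_vW\cdot\nabla_vW$.
\item Lemma \ref{lem:Pov}. We divide \eqref{eq:Pov} by $\theta^2$ and let $\theta\to0$.
\item The formula $\cE_f=\int f(a)\cE_a\d a$ and Lemma \ref{lem:rot}. Now
\[
\cE_a(g)=2\int_0^\infty r^{n-1+\gamma}\|\nabla_{\Sp}[g(a+r\,\cdot)]\|_2^2\d r,
\]
and $\|G\circ O_\phi-G\|_2\le|\phi|\,\|\nabla_{\Sp}G\|_2$.
\end{itemize}
So Theorem \ref{thm:main} holds for $\gamma>-2$. As in the proof of Theorem \ref{thm:smooth}, it implies (a), and (b) for all $q$, for $t\ge\tau/2$. For $\gamma\ge0$, these conditions and the mass bounds give the estimates on all derivatives, by \cite[Corollary 1.7]{FRW24}.
\end{proof}

\end{document}
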